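# Piecewise Korn and geometric rigidity inequalities in every dimension, with applications to brittle fracture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cracked body in $\mathbb R^d$, $d\ge2$, can be cut into pieces on which Korn's inequality and the Friesecke–James–Müller inequality hold with a uniform constant and with no loss of integrability. The cuts do not depend on the displacement, and their area is an arbitrarily small fraction of the area of the crack. Estimates of this kind were known only in the plane and in weaker forms. We deduce, in every dimension, the existence of Francfort–Marigo quasistatic crack evolutions in linearized elasticity, the periodic and stochastic homogenization of Griffith energies, and their derivation from nonlinear elasticity.

## 1. Introduction

Braides and Nodargi [BN] homogenize masonry with cohesive joints by convexity methods. They close by asking for extensions to Griffith's brittle fracture and to nonlinear elasticity. The basic obstacle for a Griffith energy
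$$\int_\Omega |e(u)|^p\,dx+\mathcal H^{d-1}(J_u),\qquad e(u)=\tfrac12(\nabla u+\nabla u^T),$$
is that Korn's inequality fails in a cracked body. The energy does not control $\nabla u$, so the coarea formula, on which the $SBV$ theory of fracture rests, is unavailable. This paper removes that obstacle.

### Previous results

To my knowledge, the best results so far are the following.

* **Zero elastic energy.** Chambolle, Giacomini and Ponsiglione [CGP] proved piecewise rigidity in every dimension.
* **Small cracks.** After [CCF, CFI], Cagnetti, Chambolle and Scardia [CCS] proved Korn's inequality in every dimension outside an exceptional set controlled by the crack. For a large crack this set may be the whole body.
* **Arbitrary cracks, $d=2$.** Friedrich [F1] proved a piecewise Korn inequality that bounds the gradient in $L^q$, $q<2$, by $e(u)$ in $L^2$. He left $q=2$ open and described higher dimensions as "currently out of reach". Friedrich and Solombrino [FSo] made the added boundary small.
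* **Nonlinear rigidity.** Friedrich and Schmidt [FSc] proved a planar estimate for a modification of the deformation. The estimate of [FKZ] for variable domains requires curvature control.
* **Applications.** Quasistatic evolutions exist in every dimension when the energy controls the full gradient [FL, DFT]. In linearized elasticity, existence is known for $d=2$ [Ch, FSo]. Homogenization of Griffith energies with separate bulk and surface cell formulas is known for $d=2$, $p\ge2$ [FPS]. Linearization is known for $d=2$ [F2], or with a second-gradient term [F3].

### The main theorem

Throughout, $d\ge2$, $1<p<\infty$, $\mathcal H=\mathcal H^{d-1}$, and $\Omega\subset\mathbb R^d$ is a bounded connected Lipschitz open set. A *crack* is a countably $\mathcal H$-rectifiable Borel set of finite $\mathcal H$-measure. Inclusions between cracks are meant up to $\mathcal H$-null sets. A *partition* $\mathcal P=(P_j)$ always means a Caccioppoli partition, and $\partial\mathcal P=\bigcup_j\partial^*P_j$.

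**Theorem 1.** Let $0<\theta\le1$. There is $C=C(\Omega,p,\theta)$ such that every crack $\Gamma\subset\Omega$ admits a partition $\mathcal P$ of $\Omega$ with
$$\mathcal H(\Omega\cap\partial\mathcal P\setminus\Gamma)\le\theta\,\mathcal H(\Gamma),\tag{1}$$
each of whose pieces $P$ of positive volume has the following properties.

(i) If $u\in GSBD^p(\Omega)$ and $J_u\subset\Gamma$, then $u\chi_P\in GSBV^p(\Omega;\mathbb R^d)$, and there is an affine map $a$ with $\nabla a$ skew such that
$$|P|^{-1/d}\|u-a\|_{L^p(P)}+\|\nabla u-\nabla a\|_{L^p(P)}\le C\|e(u)\|_{L^p(P)}.$$

(ii) If $y\in GSBV^p(\Omega;\mathbb R^d)$ and $J_y\subset\Gamma$, there is an affine map $a$ with $\nabla a\in SO(d)$ such that
$$|P|^{-1/d}\|y-a\|_{L^p(P)}+\|\nabla y-\nabla a\|_{L^p(P)}\le C\|\operatorname{dist}(\nabla y,SO(d))\|_{L^p(P)}.$$

For $\Gamma=\emptyset$ these are the classical inequalities. One cannot take $\theta=0$, since a crack may cut out an arbitrarily thin plate. Part (i) settles both the dimension question and the exponent question of [F1].

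**Corollary 2.** Let $u\in GSBD^p(\Omega)$ and $\rho>0$. Then $u=v+\sum_j a_j\chi_{P_j}$, where $\mathcal P=(P_j)$ is a partition, the $a_j$ are affine with skew gradient, $v\in SBV^p\cap L^\infty$, and
$$\mathcal H(\Omega\cap\partial\mathcal P\setminus J_u)\le\theta\mathcal H(J_u)+\rho,\qquad \|\nabla v\|_p+\rho\|v\|_\infty\le C(\Omega,p,\theta)\|e(u)\|_p .$$

### Quasistatic crack growth

Fix an open cube $U\supset\overline\Omega$ and put $O=U\setminus\overline\Omega$. For $b\in H^1(U;\mathbb R^d)$ let
$$\mathcal A(b)=\{v\in GSBD^2(U):v=b\text{ a.e. on }O\}.$$
Let $\mathbb C(x)$ be a bounded, measurable, symmetric, uniformly positive elasticity tensor. Write $\langle\xi,\zeta\rangle=\int_\Omega\mathbb C\xi:\zeta$ and $\|\xi\|^2=\langle\xi,\xi\rangle$. A pair $(u,\Gamma)$ is *stable for $b$* if $u\in\mathcal A(b)$, $\Gamma\subset\overline\Omega$ is a crack containing $J_u$, and
$$\tfrac12\|e(u)\|^2\le\tfrac12\|e(v)\|^2+\mathcal H(J_v\setminus\Gamma)\qquad\text{for all }v\in\mathcal A(b).$$

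**Theorem 3.** Let $b\in W^{1,1}(0,T;H^1(U;\mathbb R^d))$ and let $\Gamma_0\subset\overline\Omega$ be a crack. There are pairs $(u(t),\Gamma(t))$, $0\le t\le T$, such that:

1. $u(0)$ minimizes $\frac12\|e(v)\|^2+\mathcal H(J_v\setminus\Gamma_0)$ in $\mathcal A(b(0))$, and $\Gamma(0)=\Gamma_0\cup J_{u(0)}$.
2. $\Gamma(t)$ is nondecreasing, and $(u(t),\Gamma(t))$ is stable for $b(t)$ at every $t$.
3. The energy $\mathcal E(t)=\frac12\|e(u(t))\|^2+\mathcal H(\Gamma(t))$ satisfies
$$\mathcal E(t)=\mathcal E(0)+\int_0^t\langle e(u(s)),e(\dot b(s))\rangle\,ds.$$

This is the evolution proposed by Francfort and Marigo [FM]. A traction-free part of $\partial\Omega$ is modelled by including it in $\Gamma_0$.

### Homogenization and linearization

Let $f(x,\xi)$, with $\xi$ symmetric, and $g(x,\nu)=g(x,-\nu)$ be Borel functions satisfying
$$c^{-1}|\xi|^p\le f(x,\xi)\le c(1+|\xi|^p),\qquad c^{-1}\le g\le c,$$
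$$|f(x,\xi)-f(x,\xi')|\le c(1+|\xi|+|\xi'|)^{p-1}|\xi-\xi'|.$$
Assume they are $\mathbb Z^d$-periodic in $x$ or, more generally, jointly measurable $\mathbb Z^d$-stationary ergodic random integrands.

**Theorem 4.** Almost surely, the functionals
$$F_\varepsilon(u)=\int_\Omega f(x/\varepsilon,e(u))\,dx+\int_{J_u}g(x/\varepsilon,\nu_u)\,d\mathcal H$$
$\Gamma$-converge on $GSBD^p(\Omega)$, with respect to convergence in measure, to
$$F_{\rm hom}(u)=\int_\Omega f_{\rm hom}(e(u))\,dx+\int_{J_u}g_{\rm hom}(\nu_u)\,d\mathcal H .$$
Here
$$f_{\rm hom}(\xi)=\lim_{t\to\infty}t^{-d}\inf\Big\{\int_{tY}f(x,\xi+e(\varphi))\,dx:\ \varphi\in W^{1,p}_0(tY;\mathbb R^d)\Big\},$$
$$g_{\rm hom}(\nu)=\lim_{t\to\infty}t^{1-d}\inf\Big\{\int_{tY_\nu\cap\partial^*E}g(x,\nu_E)\,d\mathcal H:\ E=\{x\cdot\nu>0\}\text{ near }\partial(tY_\nu)\Big\},$$
where $Y=(-\frac12,\frac12)^d$ and $Y_\nu$ is a rotation of $Y$ with a face normal to $\nu$.

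This covers three-dimensional brittle masonry, with one toughness on the joints and another in the blocks. The unilateral contact condition of [BN] is not imposed in this paper.

Finally, let $W:\mathbb R^{d\times d}\to[0,\infty]$ be Borel, frame indifferent and $C^2$ near $I$. Assume $W(I)=0$ and $W\ge c^{-1}\operatorname{dist}^2(\cdot,SO(d))$.

**Theorem 5.** The functionals $\varepsilon^{-2}\int_\Omega W(I+\varepsilon\nabla u)+\mathcal H(J_u)$, set equal to $+\infty$ off $GSBV^2$, $\Gamma$-converge on $GSBD^2(\Omega)$, with respect to convergence in measure, to
$$\tfrac12\int_\Omega D^2W(I)[e(u),e(u)]\,dx+\mathcal H(J_u).$$

### Method

The planar proof in [F1] cuts the body into John domains. We ask less of a piece: a relative isoperimetric inequality and an upper density bound for its boundary. Section 3 shows that these two scalar conditions imply both rigidity inequalities. Section 4 constructs such pieces.

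The level-set argument in Section 3 is in the style of Krylov–Safonov and Caffarelli–Peral [CP]. The variational cutting in Section 4 is related in spirit to expander decompositions of graphs and to David–Semmes [DS]. The constant $C$ comes from a compactness argument and is not explicit.

## 2. Notation and known tools

Put $\alpha=(d-1)/d$, $Q_r(x)=x+(-r,r)^d$ and $Q_r=Q_r(0)$. Reduced boundaries are taken in $\mathbb R^d$. We write $\operatorname{Per}(E)=\mathcal H(\partial^*E)$, and $E^{(1)}$ is the set of points where $E$ has density one. Convergence of sets means convergence in measure. The symbol $\mathbb K$ stands for either $SO(d)$ or the space $\rm Skew$ of skew matrices.

See [AFP, DM] for the function spaces. The superscript $p$ means that $\nabla u$, respectively $e(u)$, is in $L^p$ and that $\mathcal H(J_u)<\infty$. We use the following results, in which $V$ is a bounded Lipschitz open set.

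**(T1) Ambrosio's compactness theorem** [AFP, Ch. 4]. Let $v_n\in GSBV^p(V;\mathbb R^m)$ have $\|v_n\|_1+\|\nabla v_n\|_p+\mathcal H(J_{v_n})$ bounded. Then a subsequence converges a.e. to some $v\in GSBV^p$, with $\nabla v_n\rightharpoonup\nabla v$ in $L^p$. Moreover $\mathcal H(J_v\cap V')\le\liminf\mathcal H(J_{v_n}\cap V')$ for every open $V'\subset V$.

**(T2) Coarea** [AFP]. For scalar $v\in GSBV^p(V)$,
$$\int_s^t\mathcal H(V\cap\partial^*\{v>\tau\}\setminus J_v)\,d\tau=\int_{\{s<v<t\}}|\nabla v|.$$
A consequence is the following [F1, Thm. 2.3]. For $v\in GSBV^p(V;\mathbb R^d)$ and $\rho>0$ there is a function $\bar v$, constant on the pieces of a partition $\mathcal R$, such that
$$v-\bar v\in SBV^p,\qquad \mathcal H(V\cap\partial\mathcal R\setminus J_v)\le\rho,\qquad \|v-\bar v\|_\infty\le C\rho^{-1}\|\nabla v\|_1.$$

**(T3) Partitions** [AFP, §4.4]. Let $\mathcal P$ be a partition of a bounded set $D$ of finite perimeter. Then $\mathcal H$-a.e. point of $D^{(1)}$ lies in some $P_j^{(1)}$ or in exactly two of the $\partial^*P_j$. Almost every other point of $\partial\mathcal P$ lies in $\partial^*D$ and in exactly one $\partial^*P_j$. With the isoperimetric inequality this gives
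$$\sum_j|P_j|^\alpha\le\sum_j\operatorname{Per}(P_j)\le2\mathcal H(\partial\mathcal P).\tag{2}$$
If $\mathcal H(\partial\mathcal P^n)$ is bounded and the pieces are ordered by decreasing volume, a subsequence converges piece by piece to a partition of $D$.

If $D=V$ and $V_k=P_1\cup\dots\cup P_k$, then $\mathcal H(V\cap\partial^*V_k)\to0$, and the sets $V_k^{(1)}$ increase to $\mathcal H$-almost all of $V$.

**(T4) Korn and Friesecke–James–Müller** [FJM, CS]. For $1<r<\infty$, a cube $Q$ and $v\in W^{1,r}(Q;\mathbb R^d)$,
$$\min_{A\in\mathbb K}\|\nabla v-A\|_{L^r(Q)}\le C(d,r)\|\operatorname{dist}(\nabla v,\mathbb K)\|_{L^r(Q)}.$$

**(T5) Piecewise rigidity** [CGP, Thms. 1.1 and A.1]. If $v\in SBV(V;\mathbb R^d)$, $\mathcal H(J_v)<\infty$ and $\nabla v\in\mathbb K$ a.e., then $v$ is affine on each piece of a partition.

**(T6) Density** [CC1, Thm. 1.1]. For $u\in GSBD^p(V)$ there are $u_n\in SBV^p\cap L^\infty$ with $\nabla u_n\in L^\infty$ such that $u_n\to u$ in measure, $e(u_n)\to e(u)$ in $L^p$, and $\mathcal H(J_{u_n}\triangle J_u)\to0$.

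We also use an elementary fact. If the coefficients of affine maps $a_n$ tend to infinity in norm, then $|a_n|\to\infty$ in measure on bounded sets. This follows by normalizing, since a nonzero affine map vanishes only on a null set.

## 3. Isoperimetry implies rigidity

**Definition.** An *$M$-cell* is a pair $(P,S)$, where $P\subset\mathbb R^d$ is a bounded set of finite perimeter and positive volume and $S\supset\partial^*P$ is a Borel set, such that
$$\mathcal H(S\cap Q_r(x))\le Mr^{d-1}\qquad\text{for all }x\text{ and }r,\tag{U}$$
$$\min\{|E|,|P\setminus E|\}^\alpha\le M\,\mathcal H(\partial^*E\setminus S)\qquad\text{for all }E\subset P\text{ of finite perimeter}.\tag{I}$$

Both conditions are invariant under translations and dilations. Let $X^p(P,S)$ be the space of $u\in GSBV^p(\mathbb R^d;\mathbb R^d)$ that vanish outside $P$ and have $J_u\subset S$. It contains $a\chi_P$ for every affine $a$.

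**Proposition 6.** There is $C=C(d,p,M)$ with the following property. For every $M$-cell and every $u\in X^p(P,S)$ there is an affine $a$ with $\nabla a\in\mathbb K$ and
$$|P|^{-1/d}\|u-a\|_{L^p(P)}+\|\nabla u-\nabla a\|_{L^p(P)}\le C\|\operatorname{dist}(\nabla u,\mathbb K)\|_{L^p(P)}.$$

Call a set $\mathcal W=F+t\mathbb K$, with $F\in\mathbb R^{d\times d}$ and $t>0$, a *well*. By scaling, (T4) holds for all wells with the same constant. The first lemma says that, at small elastic energy, regions with different gradients are almost separated by the jump set.

**Lemma 7.** Let $q>1$, let $Q$ be an open cube, and let $Z$ be a Borel set of matrices. Suppose that the wells $\mathcal W_n$ and the maps $w_n\in GSBV^q(Q;\mathbb R^d)$ satisfy
$$\sup_n\big(\|\nabla w_n\|_q+\mathcal H(J_{w_n})\big)<\infty,\qquad \operatorname{dist}(\nabla w_n,\mathcal W_n)\to0\ \text{ in }L^1(Q).$$
Then, along a subsequence, $\nabla w_n\to G$ in $L^1(Q)$, and there are sets $E_n\subset Q$ of finite perimeter with
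$$E_n\to\{G\in Z\},\qquad \mathcal H(Q\cap\partial^*E_n\setminus J_{w_n})\to0.$$

*Proof.* It suffices to treat sequences bounded in $L^\infty$. Indeed, (T2) makes the sequence bounded without changing its gradients, and adds at most $\rho$ to the jump sets. We apply the bounded case with $\rho=1,\frac12,\frac13,\dots$ to nested subsequences and diagonalize. The limit $G$ does not depend on $\rho$.

By (T1), we may thus assume that $w_n\to w\in SBV^q$ a.e. and in $L^1$, and that $\nabla w_n\rightharpoonup\nabla w$ in $L^q$. The hypotheses give a bounded sequence $B_n\in\mathcal W_n$. Hence $\operatorname{dist}(\nabla w_n,\mathcal W_n)$ is bounded in $L^q$, and it tends to zero in $L^r$ for a fixed $r\in(1,q)$.

*Step 1: the gradients converge strongly.* Put $z_n=w_n-w$ and $H_n=\chi_Q\nabla z_n$. Choose $\epsilon_n\to0$ with $|\{|z_n|>\epsilon_n\}|\to0$. Truncate the components of $z_n$ at $\pm\epsilon_n$ and extend by zero. The distributional gradient of the resulting function differs from $H_n\,dx$ by a measure of mass at most
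$$\int_{\{|z_n|>\epsilon_n\}}|\nabla z_n|+C\epsilon_n\big(\mathcal H(J_{z_n})+\mathcal H(\partial Q)\big)\to0 .$$
Mollifying at a small enough scale gives $\zeta_n\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ with $h_n:=\nabla\zeta_n-H_n\to0$ in $L^1$.

Let $\Pi=\nabla\Delta^{-1}\operatorname{div}$ be the projection onto gradients, applied row by row. It is bounded on $L^q$ and of weak type $(1,1)$. Write $\Pi H_n=\nabla\phi_n$ with $\phi_n\in W^{1,q}_{\rm loc}$. Since $\Pi\nabla\zeta_n=\nabla\zeta_n$,
$$\nabla\phi_n-H_n=h_n-\Pi h_n\to0\quad\text{in measure}.$$
The left side is bounded in $L^q$, so it tends to zero in $L^r(Q)$. In particular $\nabla\phi_n\rightharpoonup0$ in $L^r(Q)$.

Let $Q'\subset Q$ be a cube and let $F'$ be the mean of $\nabla w$ on $Q'$. Apply (T4) to $F'x+\phi_n$ and the well $\mathcal W_n$. Since the mean of $\nabla\phi_n$ on $Q'$ tends to zero,
$$\limsup_n\|\nabla\phi_n\|_{L^r(Q')}\le C\limsup_n\|\operatorname{dist}(F'+\nabla\phi_n,\mathcal W_n)\|_{L^r(Q')}\le C\|\nabla w-F'\|_{L^r(Q')}.$$
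Sum the $r$-th powers over a dyadic subdivision of $Q$ and let the mesh tend to zero. This gives $\nabla\phi_n\to0$ in $L^r(Q)$. Hence $\nabla w_n\to G:=\nabla w$ in $L^r(Q)$.

*Step 2: the limit is piecewise affine.* We may assume that $B_n\to B$ and that all the wells come from the same $\mathbb K$.

If $\mathbb K={\rm Skew}$, then $G\in B+{\rm Skew}$ a.e. Otherwise $\mathcal W_n=B_n+t_nR_n(SO(d)-I)$, and we may assume $R_n\to R\in SO(d)$ and $t_n\to t\in[0,\infty]$. If $t<\infty$, then $G\in B-tR+t\,SO(d)$ a.e. If $t=\infty$, then $G\in B+R\,{\rm Skew}$ a.e., because every $X\in t_n(SO(d)-I)$ satisfies $X+X^T=-X^TX/t_n$.

In each case (T5) applies after an affine change of $w$; for $t=0$ use the skew case. We obtain $w=\sum_ja_j\chi_{D_j}$, with a partition $(D_j)$ of $Q$ and distinct affine maps $a_j$. Put $A_j=\nabla a_j$. A nonzero skew matrix has rank at least two, and so does the difference of two distinct rotations. Thus $A_i-A_j$ is either zero or of rank at least two.

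*Step 3: separation.* Fix $j$ and set $\psi_n=|w_n-a_j|$ and $\psi=|w-a_j|$. Then $\{\psi=0\}=D_j$ up to a null set. Consider
$$\gamma(t)=\frac1t\int_{\{\psi\le2t\}}|G-A_j|=\sum_i\frac{|A_i-A_j|}{t}\,\big|D_i\cap\{|a_i-a_j|\le2t\}\big| .$$
If $A_i\ne A_j$, the rank condition shows that the volume in the $i$-th term is $O(t^2)$. So each term tends to zero as $t\to0$.

The set $\{|a_i-a_j|\le2t\}$ also lies in a slab of width $Ct/|A_i-A_j|$. Almost every hyperplane section of $D_i$ parallel to the slab has area at most $\operatorname{Per}(D_i)$. So the $i$-th term is at most $C\operatorname{Per}(D_i)$, and $\gamma(t)\to0$ by dominated convergence.

By the coarea formula there is $\tau_n\in(t,2t)$ such that $D_j^n=\{\psi_n\le\tau_n\}$ has finite perimeter and
$$\mathcal H(Q\cap\partial^*D_j^n\setminus J_{w_n})\le\frac1t\int_{\{\psi_n\le2t\}}|\nabla w_n-A_j| .$$
By Step 1, the upper limit of the right side is at most $\gamma(t)$. Also $\limsup_n|D_j^n\triangle D_j|\le|\{0<\psi\le2t\}|$. Both bounds vanish as $t\to0$.

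Finally, $\{G\in Z\}$ is a union of some of the $D_j$. Taking finite unions of the sets $D_j^n$ and diagonalizing gives $E_n$. ∎

In the next lemma it is essential that $c_0$ does not depend on $s$ or $L$.

**Lemma 8.** Put $c_0=\frac12(dM)^{-d}$. For all $q>1$ and $s,L>0$ there is $\delta=\delta(d,q,M,s,L)>0$ with the following property. Let $(P,S)$ be an $M$-cell, $\mathcal W$ a well, and $w\in X^q(P,S)$. Let $f$ be an entry of $\nabla w$ or of $-\nabla w$. If
$$|\{f>0\}|\le\tfrac12|P|,\qquad |\{f>2\}\cap Q_1|\ge s,$$
$$\int_{Q_2}|\nabla w|^q\le L,\qquad\int_{P\cap Q_2}\operatorname{dist}(\nabla w,\mathcal W)\le\delta,$$
then $|\{f>1\}\cap Q_2|\ge c_0$.

*Proof.* Otherwise there is a sequence of counterexamples with $\delta_n\to0$ and $f_n=\ell(\nabla w_n)$ for a fixed signed entry $\ell$. Since $|P_n\cap Q_2|\ge s$, there is a bounded sequence $B_n\in\mathcal W_n$. On $Q_2$ put
$$\tilde w_n=w_n+B_nx\,\chi_{Q_2\setminus P_n}.$$
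The jump set of $\tilde w_n$ lies in $S_n$, so it has bounded measure by (U).

Apply Lemma 7 to $\tilde w_n$ with $Z=\{\ell>3/2\}$, and intersect the resulting sets with $P_n$. By (U), we may assume that $P_n\cap Q_2$ converges. Since $\partial^*P_n\subset S_n$, we obtain sets $E_n\subset P_n\cap Q_2$ converging to a set $E$, with
$$\beta_n:=\mathcal H(Q_2\cap\partial^*E_n\setminus S_n)\to0.$$
The strong convergence of the gradients gives
$$|E_n\setminus\{f_n>1\}|\to0,\qquad|Q_2\cap\{f_n>2\}\setminus E_n|\to0 .$$
Therefore $|E|\le c_0$, $|E\cap Q_1|\ge s$, and $2|E_n|\le|P_n|+\eta_n$ for some $\eta_n\downarrow0$.

Let $m_n(r)=|E_n\cap Q_r|$ and $m(r)=|E\cap Q_r|$. Then $|P_n|-m_n(r)\ge m_n(r)-\eta_n$. Condition (I), applied to $E_n\cap Q_r$, gives
$$(m_n(r)-\eta_n)_+^\alpha\le M\big(\beta_n+m_n'(r)\big)\quad\text{for a.e. }r\in(0,2).$$
Integrate over an arbitrary interval and let $n\to\infty$. It follows that the Lipschitz function $m$ satisfies $m^\alpha\le Mm'$ a.e. As $m(1)>0$, we get $(m^{1/d})'\ge1/(dM)$ on $(1,2)$. Hence $|E|=m(2)\ge2c_0$, a contradiction. ∎

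*Proof of Proposition 6.* Let $F$ be a matrix whose entries are medians on $P$ of the entries of $\nabla u$. Put
$$w=(u-Fx)\chi_P,\qquad h=\operatorname{dist}(\nabla u,\mathbb K)\chi_P.$$
Every signed entry $f$ of $\nabla w$ satisfies $|\{f>0\}|\le|P|/2$.

Fix $q\in(1,p)$. Let $s\in(0,1)$ and $L>0$ be chosen later, and take $\delta$ from Lemma 8. With $\mathcal M$ the centered maximal operator over cubes, set
$$N_\lambda=\{4^d\mathcal M(|\nabla w|^q)>L\lambda^q\}\cup\{4^d\mathcal Mh>\delta\lambda\},\qquad\lambda>0.$$

Let $x\notin N_\lambda$ be a density point of $\{f>2\lambda\}$. There is a largest $r=r(x)>0$ with
$$|\{f>2\lambda\}\cap Q_r(x)|\ge sr^d,$$
and it satisfies $r^d\le|P|/s$. Apply Lemma 8 to $w(x+r\,\cdot)/(r\lambda)$, the rescaled cell, and the well $(\mathbb K-F)/\lambda$. Together with the maximality of $r$, this gives
$$|\{f>\lambda\}\cap Q_{2r}(x)|\ge c_0r^d,\qquad|\{f>2\lambda\}\cap Q_{10r}(x)|\le10^dsr^d .$$
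Vitali's covering lemma, applied to the cubes $Q_{2r(x)}(x)$, yields
$$|\{f>2\lambda\}|\le\frac{10^ds}{c_0}|\{f>\lambda\}|+|N_\lambda| .$$
Multiply by $p\lambda^{p-1}$, integrate, and use the maximal theorem in $L^{p/q}$ and $L^p$:
$$2^{-p}\|f_+\|_p^p\le\frac{10^ds}{c_0}\|f_+\|_p^p+C_1L^{-p/q}\|\nabla w\|_p^p+C_1\delta^{-p}\|h\|_p^p,$$
where $C_1=C_1(d,p,q)$. All terms are finite.

Choose $s$ so small that the first term on the right can be absorbed. Sum over the $2d^2$ signed entries, and choose $L$ so large that the second term can be absorbed. This fixes $\delta$ and proves
$$\|\nabla u-F\|_{L^p(P)}\le C\|h\|_p.$$
By the triangle inequality, $\operatorname{dist}(F,\mathbb K)|P|^{1/p}\le(C+1)\|h\|_p$. So $F$ may be replaced by a nearest point $A\in\mathbb K$.

It remains to prove a Poincaré inequality. Let $v$ be a component of $u-Ax$, let $m$ be a median of $v$ on $P$, and put $z=\min\{(v-m)_\pm,k\}\chi_P$. For a.e. $t>0$, condition (I) gives
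$$|\{z>t\}|\le M|P|^{1/d}\mathcal H(\partial^*\{z>t\}\setminus S).$$
By the coarea formula, $\int z^p\le pM|P|^{1/d}\int z^{p-1}|\nabla z|$. Hölder's inequality and $k\to\infty$ give $\|(v-m)_\pm\|_{L^p(P)}\le pM|P|^{1/d}\|\nabla v\|_{L^p(P)}$. ∎

## 4. Cutting a cracked body into cells

For a crack $\Gamma$ and a set $D$ of finite perimeter, put
$$\Gamma_D=\partial^*D\cup(\Gamma\cap D^{(1)}).$$
If $D\subset\Omega$, $u\in GSBV^p(\Omega;\mathbb R^d)$ and $J_u\subset\Gamma$, then $u\chi_D$, extended by zero, is in $GSBV^p(\mathbb R^d;\mathbb R^d)$ and jumps only on $\Gamma_D$.

**Proposition 9.** There is $M=M(\Omega,\theta)$ with the following property. For every crack $\Gamma\subset\Omega$ and every $\eta>0$ there is a partition of $\Omega$ satisfying (1), in which one exceptional piece has volume at most $\eta$ and every other piece $P$ of positive volume gives an $M$-cell $(P,\Gamma_P)$.

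*Proof.*

*Step 1: selecting cubes where the crack is dense.* Fix a half-open cube $T_0$ whose interior contains $\overline\Omega$. We use its half-open dyadic subcubes, with $T_0$ in generation $0$. Write $l(Q)$ for the side length, $\sigma(Q)=l(Q)^{d-1}$, and $\mu=\mathcal H\llcorner\Gamma$. Put $\Lambda=1+4d/\theta$.

For $N\ge1$, let $\mathcal B$ be the family of maximal cubes among those of generation at least $N$ with $\mu(Q)>\Lambda\sigma(Q)$. These cubes are disjoint, and their total volume is at most $2^{-N}l(T_0)\mathcal H(\Gamma)$. Fix $N$ so that this is at most $\eta$. The exceptional piece is $\Omega\cap\bigcup\mathcal B$.

We now modify a measure $\nu$, initially equal to $\mu$. To *select* a cube $Q$ means to replace $\nu\llcorner Q$ by a point mass $\sigma(Q)$ at the center of $Q$. First select all cubes of $\mathcal B$. Then inspect generations $N-1,\dots,0$ in this order, and select each cube with current mass $\nu(Q)>\Lambda\sigma(Q)$.

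Each selection lowers the total mass by at least $(\Lambda-1)\sigma(Q)$. Hence the family $\mathcal S$ of selected cubes satisfies
$$X_1:=\sum_{Q\in\mathcal S}\mathcal H(\partial Q)\le\frac{2d}{\Lambda-1}\mathcal H(\Gamma)=\frac\theta2\mathcal H(\Gamma).\tag{3}$$

Let $R$ be a dyadic cube not contained in a cube of $\mathcal B$. Let $\mathcal C(R)$ be the family of maximal cubes among the selected cubes strictly contained in $R$, and put $R'=R\setminus\bigcup\mathcal C(R)$. We claim that
$$\mu(R')+\sum_{Q\in\mathcal C(R)}\sigma(Q)\le2\Lambda\sigma(R).\tag{4}$$
If $R$ has generation at least $N$, the left side is at most $\mu(R)\le\Lambda\sigma(R)$. Otherwise it equals the mass of $R$ just before $R$ is inspected. At that moment each of the $2^d$ children of $R$ has mass at most $\Lambda2^{1-d}\sigma(R)$. This proves (4).

*Step 2: regions with an upper density bound.* Call the finitely many sets
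$$D=\Omega\cap T',\qquad T\in(\mathcal S\setminus\mathcal B)\cup\{T_0\},$$
*regions*. Together with the exceptional piece they partition $\Omega$. By (3) they have finite perimeter, and
$$\Gamma_D\subset\partial\Omega\cup\partial T\cup\Sigma_T,\qquad\text{where }\ \Sigma_T=(\Gamma\cap T')\cup\bigcup_{Q\in\mathcal C(T)}\partial Q .$$
We claim that
$$\mathcal H(\Gamma_D\cap Q_r(x))\le M_0r^{d-1}\quad\text{for all }x,r,\qquad M_0=M_0(\Omega,\theta).\tag{5}$$

Only $\Sigma_T$ needs attention. If $r\ge l(T)/2$, use (4) with $R=T$. Otherwise choose a dyadic side length $l\in(r,2r]$. At most $C(d)$ cubes of $\mathcal C(T)$ of side at least $l$ meet $Q_r(x)$, and each contributes at most $C(d)r^{d-1}$.

All other contributions come from at most $C(d)$ dyadic cubes $R\subset T$ of side $l$ that are not contained in a cube of $\mathcal C(T)$. For such $R$ we have $R'=R\cap T'$ and $\mathcal C(R)=\{Q\in\mathcal C(T):Q\subset R\}$. By (4), each contributes at most $4d\Lambda l^{d-1}$. This proves (5).

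*Step 3: a minimal partition of each region.* Fix a region $D$. Let $\epsilon\in(0,\frac14]$ be small, depending only on $\Omega$ and $\theta$. Among partitions of $D$ we minimize
$$\mathcal J(\mathcal P)=\mathcal H(\partial\mathcal P\setminus\Gamma_D)-\epsilon\sum_j|P_j|^\alpha=\sum_j\Big(\tfrac12\mathcal H(\partial^*P_j\setminus\Gamma_D)-\epsilon|P_j|^\alpha\Big).$$
By (2), $\mathcal J(\mathcal P)\ge\frac12\mathcal H(\partial\mathcal P)-\mathcal H(\Gamma_D)$. So minimizing sequences are compact by (T3). Lower semicontinuity needs an argument, because of the negative term.

Given $\kappa>0$, choose a compact $K\subset\Gamma_D$ with $\mathcal H(\Gamma_D\setminus K)<\kappa$ that is a finite disjoint union of compact subsets of rotated entire $1$-Lipschitz graphs. Each side of such a graph $\mathcal G$ is bi-Lipschitz to a half-space. Hence
$$|E|^\alpha\le c_d\,\mathcal H(\partial^*E\setminus\mathcal G)$$
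for all bounded sets $E$ of finite perimeter.

Take $r$ so small that a closed cube of side $r$ meets at most one of the compact subsets forming $K$. Given $E$, Fubini's theorem provides a cubic grid of mesh $r$ whose hyperplanes meet $\partial^*E$ in a null set and $E^{(1)}$ in area at most $d|E|/r$. Apply the last inequality to the part of $E$ in each grid cube and sum:
$$|E|^\alpha\le c_d\big(\mathcal H(\partial^*E\setminus K)+2d|E|/r\big).$$
If $2c_d\epsilon\le1$, the functional
$$\Phi(E)=\tfrac12\mathcal H(\partial^*E\setminus K)+d|E|/r-\epsilon|E|^\alpha$$
is therefore nonnegative. It is lower semicontinuous because $K$ is closed. By Fatou's lemma, $\sum_j\Phi(P_j)-d|D|/r$ is lower semicontinuous on partitions of $D$. It differs from $\mathcal J$ by at most $\kappa$. Since $\kappa$ is arbitrary, $\mathcal J$ is lower semicontinuous and has a minimizer $\mathcal P_D$.

*Step 4: the pieces are cells.* Let $P\in\mathcal P_D$ and let $E\subset P$ have finite perimeter. Splitting $P$ into $E$ and $P\setminus E$ adds only the boundary $\partial^*E\cap P^{(1)}$. On $P^{(1)}$, both $\Gamma_D$ and $\Gamma_P$ coincide with $\Gamma$. So minimality gives
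$$\mathcal H(\partial^*E\setminus\Gamma_P)\ge\epsilon\big(|E|^\alpha+|P\setminus E|^\alpha-|P|^\alpha\big)\ge\frac\epsilon d\min\{|E|,|P\setminus E|\}^\alpha .$$
Here we used $(a+b)^\alpha-b^\alpha\le\alpha a^\alpha$ for $0\le a\le b$. This is (I).

Next let $Q=Q_r(x)$, and compare $\mathcal P_D$ with the partition formed by $D\cap Q$ and the sets $P_j\setminus Q$. Using subadditivity of $t^\alpha$ and then (2), we find
$$\mathcal H(Q\cap\partial\mathcal P_D\setminus\Gamma_D)\le\mathcal H(\partial Q)+\epsilon\sum_j|P_j\cap Q|^\alpha\le\mathcal H(\partial Q)+2\epsilon\big(\mathcal H(Q\cap\partial\mathcal P_D)+\mathcal H(\partial Q)\big).$$
Since $\epsilon\le\frac14$, this implies
$$\mathcal H(Q\cap\partial\mathcal P_D)\le2\mathcal H(Q\cap\Gamma_D)+3\mathcal H(\partial Q).$$
As $\Gamma_P\subset\partial\mathcal P_D\cup\Gamma_D$, condition (U) follows from (5).

*Step 5: the area of the cuts.* Let $\mathcal P$ consist of the exceptional piece and the pieces of all the $\mathcal P_D$. Put $X_2=\sum_D\mathcal H(\partial\mathcal P_D\setminus\Gamma_D)<\infty$. Then
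$$\mathcal H(\Omega\cap\partial\mathcal P\setminus\Gamma)\le X_1+X_2.$$
Comparing each $\mathcal P_D$ with the trivial partition of $D$ gives
$$X_2\le\epsilon\sum_D\Big(\sum_{P\in\mathcal P_D}|P|^\alpha-|D|^\alpha\Big)\le\epsilon\sum_{|P|\le|\Omega|/2}|P|^\alpha\le2\epsilon C_\Omega\big(\mathcal H(\Gamma)+X_1+X_2\big).$$
For the second inequality, note that at most one piece has volume above $|\Omega|/2$, and its term is dominated by that of its region. The third is the relative isoperimetric inequality in $\Omega$. For small $\epsilon$ we obtain $X_2\le\frac\theta2\mathcal H(\Gamma)$. Together with (3), this proves (1). ∎

## 5. Proof of the main theorem

*Proof of Theorem 1.* Give $\mathcal U=\{u\in GSBD^p(\Omega):J_u\subset\Gamma\}$ a metric for convergence of $u$ in measure and of $e(u)$ in $L^p$. As a subspace of a separable metric space, $\mathcal U$ has a dense sequence $(u^k)_{k\ge1}$.

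By (T6), choose $u^k_n\in SBV^p$ within distance $1/n$ of $u^k$, with $\mathcal H(J_{u_n^k}\setminus\Gamma)\le2^{-k}/n$. Put
$$\Gamma_n=\Gamma\cup\bigcup_kJ_{u^k_n}.$$
Then $\mathcal H(\Gamma_n\setminus\Gamma)\le1/n$, and every $u\in\mathcal U$ is a limit of maps $u_n\in SBV^p$ with $J_{u_n}\subset\Gamma_n$.

Apply Proposition 9 to $\Gamma_n$ with $\eta=1/n$. By (T3), a subsequence of the resulting partitions $\mathcal P^n$ converges to a partition $\mathcal P$. For compact $K\subset\Gamma$, lower semicontinuity of perimeter in $\Omega\setminus K$ gives
$$\mathcal H(\Omega\cap\partial\mathcal P\setminus K)\le\theta\mathcal H(\Gamma)+\mathcal H(\Gamma\setminus K).$$
Letting $K$ exhaust $\Gamma$ in measure proves (1).

Let $P=\lim P^n$ be a piece of positive volume. For large $n$, $P^n$ is not exceptional. Given $u\in\mathcal U$, take $u_n$ as above. Proposition 6 gives affine maps $a_n$ with skew gradient such that $v_n=(u_n-a_n)\chi_{P^n}$ satisfies
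$$|P^n|^{-1/d}\|v_n\|_p+\|\nabla v_n\|_p\le C\|e(u_n)\|_{L^p(P^n)}\longrightarrow C\|e(u)\|_{L^p(P)} .$$
The sets $J_{v_n}$ have bounded measure. By (T1), a subsequence of $v_n$ converges a.e. to some $v\in GSBV^p$ that vanishes outside $P$.

On $P$ we have $a_n\to u-v$ in measure. So the $a_n$ are bounded, and a subsequence converges to an affine map $a$ with skew gradient. Thus $v=(u-a)\chi_P$, and lower semicontinuity of the norms gives (i).

For (ii), repeat the argument with the constant sequence $y$ and $\mathbb K=SO(d)$. ∎

*Proof of Corollary 2.* Apply Theorem 1 with $\Gamma=J_u$ and sum the $p$-th powers of the estimates. By (T1), applied to the partial sums, $v_0=\sum_j(u-a_j)\chi_{P_j}$ belongs to $GSBV^p$, with $\|\nabla v_0\|_p\le C\|e(u)\|_p$. By (T3), $J_{v_0}\subset J_u\cup\partial\mathcal P$. Apply (T2) to $v_0$ and take the common refinement of the two partitions. ∎

The applications use Theorem 1 in the following sequential form.

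**Lemma 10.** Let $u_n\in GSBD^p(\Omega)$ have $\|e(u_n)\|_p+\mathcal H(J_{u_n})$ bounded, and let $\eta>0$. Along a subsequence there are partitions $\mathcal P^n\to\mathcal P$ with
$$\mathcal H(\Omega\cap\partial\mathcal P^n\setminus J_{u_n})\le\eta,$$
such that each piece $P_j$ of positive volume is of one of two types:

* *bounded*: the maps $u_n\chi_{P_j^n}\in GSBV^p$ and their gradients are bounded in $L^p$;
* *escaping*: $|u_n|\to\infty$ in measure on $P_j$.

*Proof.* Apply Theorem 1 to $\Gamma=J_{u_n}$, with $\theta\sup_n\mathcal H(J_{u_n})\le\eta$, and use (T3). Let $a_j^n$ be the affine map associated with $P_j^n$. After a diagonal extraction, for each $j$ the sequence $a_j^n$ is either bounded or tends to infinity in norm. These are the two cases. ∎

From now on we discard the indices $j$ with $|P_j|=0$.

## 6. Homogenization and linearization

*Proof of Theorem 4.* For $\kappa\in\{1,\frac12,\frac13,\dots\}$ define on $GSBV^p$
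$$F^\kappa_\varepsilon(u)=F_\varepsilon(u)+\kappa\int_\Omega|\nabla u|^p.$$
The bulk density now controls the full gradient, and the theorem of Cagnetti, Dal Maso, Scardia and Zeppieri [CDSZ, Thms. 3.12 and 3.13] applies. It states that, almost surely, $F^\kappa_\varepsilon$ $\Gamma$-converges in measure to
$$F^\kappa_{\rm hom}(u)=\int_\Omega f^\kappa_{\rm hom}(\nabla u)+\int_{J_u}g_{\rm hom}(\nu_u)\,d\mathcal H,\qquad u\in GSBV^p.$$
Here $f^\kappa_{\rm hom}$ is the limit of the Sobolev cell problems for $f(x,\operatorname{sym}\xi)+\kappa|\xi|^p$.

The surface density in [CDSZ] is the limit of cell problems over piecewise constant maps $v$ with boundary values $0$ and $\zeta$. Our $g$ does not depend on the jump height, so replacing $v$ by $\zeta\chi_{\{v=\zeta\}}$ does not increase the energy. This gives the stated formula for $g_{\rm hom}$, which is independent of $\zeta$ and $\kappa$.

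Korn's inequality in $W^{1,p}_0(tY)$ has a constant independent of $t$. So the normalized bulk cell minima with and without the $\kappa$-term differ by at most $C\kappa(1+|\xi|^p)$. Hence the limit defining $f_{\rm hom}$ exists, and
$$f_{\rm hom}(\operatorname{sym}\xi)\le f^\kappa_{\rm hom}(\xi)\le f_{\rm hom}(\operatorname{sym}\xi)+C\kappa(1+|\xi|^p).\tag{6}$$

*Lower bound.* Let $u_n\to u$ in measure and $F_{\varepsilon_n}(u_n)\to m<\infty$. Apply Lemma 10. No piece is escaping. Put
$$V_k^n=\bigcup_{j\le k}P^n_j,\qquad V_k=\bigcup_{j\le k}P_j,\qquad v_n=u_n\chi_{V_k^n}.$$
Then $v_n\to u\chi_{V_k}$ in measure and $\sup_n\|\nabla v_n\|_p<\infty$. Therefore
$$F_{\rm hom}(u\chi_{V_k})\le\liminf_nF^\kappa_{\varepsilon_n}(v_n)\le m+c\eta+c|\Omega\setminus V_k|+\kappa\sup_n\|\nabla v_n\|_p^p .$$
The left side is at least $\int_{V_k}f_{\rm hom}(e(u))+\int_{J_u\cap V_k^{(1)}}g_{\rm hom}(\nu_u)\,d\mathcal H$. Let $\kappa\to0$, then $k\to\infty$ using (T3), and then $\eta\to0$. This gives $F_{\rm hom}(u)\le m$.

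*Upper bound.* For $u\in GSBV^p$, the $\Gamma$-limsup is at most $F^\kappa_{\rm hom}(u)$ for every $\kappa$. By (6) it is at most $F_{\rm hom}(u)$.

For general $u$, take the partition of Theorem 1 with $\Gamma=J_u$. Then $u\chi_{V_k}\in GSBV^p$ converges to $u$ in measure, and $\limsup_kF_{\rm hom}(u\chi_{V_k})\le F_{\rm hom}(u)$ by (T3). The lower semicontinuity of the $\Gamma$-limsup completes the proof. ∎

*Proof of Theorem 5.* The quadratic form $D^2W(I)$ is nonnegative and depends only on the symmetric part of its argument. If $\nabla u\in L^\infty$, the constant sequence is a recovery sequence by Taylor's formula. The upper bound then follows from (T6).

Now let $u_n\to u$ in measure with bounded energy. Apply Theorem 1(ii) to $y_n=x+\varepsilon_nu_n$ and divide by $\varepsilon_n$. On each piece, $u_n$ differs from an affine map by a function that is bounded in $L^2$ together with its gradient. So the proof of Lemma 10 applies unchanged, and no piece is escaping.

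Define $v_n=u_n\chi_{V_k^n}$ as above and put $v=u\chi_{V_k}$. By (T1), $\nabla v_n\rightharpoonup\nabla v$ in $L^2$ and $\mathcal H(J_v)\le\liminf\mathcal H(J_{u_n})+\eta$. The fields $\nabla v_n\,\chi_{\{|\nabla v_n|\le\varepsilon_n^{-1/2}\}}$ have the same weak limit. Taylor's formula and convexity give
$$\liminf_n\varepsilon_n^{-2}\int_\Omega W(I+\varepsilon_n\nabla u_n)\ge\tfrac12\int_{V_k}D^2W(I)[e(u),e(u)].$$
Since $J_u\cap V_k^{(1)}\subset J_v$, letting $k\to\infty$ and then $\eta\to0$ proves the lower bound. ∎

## 7. Quasistatic crack growth

We follow the time-discretization scheme of [FL]. The new point is Lemma 11, which makes the scalar jump transfer theorem available in $GSBD^2$. We use two more published results.

**(T7) Compactness in $GSBD$** [CC2, Thm. 1.1]. Let $u_n\in GSBD^2(U)$ have $\|e(u_n)\|_{L^2(U)}+\mathcal H(J_{u_n})$ bounded. Along a subsequence there are a set $A$ of finite perimeter and $u\in GSBD^2(U)$ with the following properties. On $A$, $|u_n|\to\infty$ a.e. and $u=0$. On $U\setminus A$, $u_n\to u$ a.e. and $e(u_n)\rightharpoonup e(u)$ in $L^2$.

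**(T8) Jump transfer** [FL, Thm. 2.1]. Let scalar functions $z_n\in SBV(U)$ satisfy $J_{z_n}\subset\overline\Omega$. Suppose that $|\nabla z_n|$ converges weakly in $L^1$, and that $z_n\to z\in SBV(U)$ in $L^1$ with $\mathcal H(J_z)<\infty$. Then for every $\phi\in SBV^2(U)$ there are $\phi_n\in SBV(U)$, equal to $\phi$ on $O$, such that $\nabla\phi_n\to\nabla\phi$ in $L^2$ and
$$\mathcal H\big((J_{\phi_n}\setminus J_{z_n})\setminus(J_\phi\setminus J_z)\big)\to0 .$$
Applied to each component, this also holds for vector-valued $\phi$.

### Inherited cracks

Let $\Gamma_0\subset\Gamma_n\subset\overline\Omega$ be cracks with $\sup_n\mathcal H(\Gamma_n)<\infty$. We say that a Borel set $\Gamma\subset\overline\Omega$ is *inherited* from $(\Gamma_n)$ if the following holds.

For every $\eta>0$, every subsequence has a further subsequence along which there are scalar functions $z_n\in SBV^2(U)$ that vanish on $O$, have $\|z_n\|_\infty+\|\nabla z_n\|_2$ bounded, converge in $L^1$ to some $z$, and satisfy
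$$\limsup_n\mathcal H(J_{z_n}\setminus\Gamma_n)\le\eta,\qquad\mathcal H\big(\Gamma\setminus(J_z\cup\Gamma_0)\big)\le\eta .$$

Applying (T1) in $U\setminus K$, with $K\subset\Gamma_0$ compact, shows that an inherited set satisfies
$$\mathcal H(\Gamma\cup\Gamma_0)\le\liminf_n\mathcal H(\Gamma_n).\tag{7}$$
Finite unions of inherited sets are inherited, because $J_{z+tz'}=J_z\cup J_{z'}$ up to a null set for all but countably many $t\in\mathbb R$. By (7), a countable union of inherited sets has finite measure, so it is inherited as well.

**Lemma 11.** Let $b_n\to b$ in $H^1(U;\mathbb R^d)$. Let $u_n\in\mathcal A(b_n)$ have $\|e(u_n)\|$ bounded and $J_{u_n}\subset\Gamma_n$. Along the subsequence given by (T7), the limit $u$ belongs to $\mathcal A(b)$ and $J_u$ is inherited.

*Proof.* Since $u_n=b_n$ on $O$, we have $|A\cap O|=0$ and $u\in\mathcal A(b)$. Given a subsequence and $\eta>0$, apply Lemma 10 in $U$ to $u_n-b_n$. The union of the escaping pieces is $A$, up to a null set. Hence
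$$u=b+\sum_{j\text{ bounded}}(u-b)\chi_{P_j}-\sum_{j\text{ escaping}}b\chi_{P_j}.$$
Consider the following countable family of scalar sequences:

* for bounded $j$ and $k\in\mathbb N$, the components of $(u_n-b_n)\chi_{P_j^n}$ truncated at $\pm k$;
* for escaping $j$, the functions $\chi_{P^n_j\cap\Omega}$.

Each sequence vanishes on $O$, is bounded in $L^\infty$, has gradients bounded in $L^2$, and converges in $L^1$. By the formula for $u$ and (T3), the jump sets of the limits cover $J_u$. So a generic linear combination $z_n\to z$ of finitely many of these sequences satisfies $\mathcal H(J_u\setminus J_z)\le\eta$.

Let $I$ be the finite set of escaping indices used. Then
$$J_{z_n}\subset\Gamma_n\cup(U\cap\partial\mathcal P^n)\cup\bigcup_{j\in I}\big(\partial\Omega\cap(P_j^n)^{(1)}\big).$$
By the trace inequality in $BV(O)$, the last union has measure at most
$$C_O\sum_{j\in I}\big(\mathcal H(O\cap\partial^*P^n_j)+|O\cap P_j^n|\big)\le2C_O\eta+o(1).$$
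Here we used that $u_n$ has no jump in $O$ and that $|O\cap P_j|=0$ for $j\in I$. Thus $\limsup_n\mathcal H(J_{z_n}\setminus\Gamma_n)\le(1+2C_O)\eta$. As $\eta$ is arbitrary, $J_u$ is inherited. ∎

**Lemma 12.** In Lemma 11, suppose also that $(u_n,\Gamma_n)$ is stable for $b_n$. Then $\|e(u_n)-e(u)\|\to0$, and $(u,\Gamma)$ is stable for $b$ for every inherited crack $\Gamma\supset J_u$.

*Proof.* We first show that, for every $v\in\mathcal A(b)$,
$$\limsup_n\tfrac12\|e(u_n)\|^2\le\tfrac12\|e(v)\|^2+\mathcal H(J_v\setminus\Gamma).\tag{8}$$
Put $\phi=v-b$ and apply Corollary 2 to $\phi$ in $U$. With $V_k$ the union of the first $k$ pieces, the maps $\phi\chi_{V_k}$ lie in $SBV^2$ and vanish on $O$. Their strains converge to $e(\phi)$ in $L^2$, and their additional jump sets have measure tending to zero. So we may assume $\phi\in SBV^2$.

Take a subsequence attaining the upper limit in (8). Take $z_n$ from the definition of inheritance, and extract further so that $|\nabla z_n|$ converges weakly. Let $\phi_n$ be given by (T8). Then $v_n=b_n+\phi_n$ belongs to $\mathcal A(b_n)$ for large $n$, and $e(v_n)\to e(v)$ in $L^2$. Since $\Gamma_0\subset\Gamma_n$,
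$$\limsup_n\mathcal H(J_{v_n}\setminus\Gamma_n)\le\mathcal H\big(J_\phi\setminus(J_z\cup\Gamma_0)\big)+\eta\le\mathcal H(J_v\setminus\Gamma)+2\eta .$$
Testing the stability of $(u_n,\Gamma_n)$ with $v_n$ and letting $\eta\to0$ proves (8).

Choosing $\Gamma=J_u$ and $v=u$ gives $\limsup\|e(u_n)\|\le\|e(u)\|$. By (T7), and because $e(u)=0$ on $A$, we also have $\langle e(u_n),e(u)\rangle\to\|e(u)\|^2$. So the strains converge strongly, and (8) is the asserted stability. ∎

### Proof of Theorem 3

*Step 1: two comparison estimates.* Let $(u,\Gamma)$ and $(u',\Gamma')$ be stable for $b$ and $b'$, with $\Gamma\subset\Gamma'$. Put $\beta=e(b'-b)$. Testing the first pair with $u'-b'+b$ gives
$$\tfrac12\|e(u)\|^2+\mathcal H(\Gamma)\le\tfrac12\|e(u')\|^2+\mathcal H(\Gamma')-\langle e(u'),\beta\rangle+\tfrac12\|\beta\|^2.\tag{9}$$
Testing the second pair with $u'+\tau(u-u'+b'-b)$, $\tau\in\mathbb R$, gives $\langle e(u'),e(u)-e(u')+\beta\rangle=0$. Combined with (9), this yields
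$$\|e(u)-e(u')\|^2\le2\mathcal H(\Gamma'\setminus\Gamma)+\|\beta\|^2.\tag{10}$$

*Step 2: the discrete evolution.* For any crack $\Gamma'\subset\overline\Omega$, the functional $\frac12\|e(v)\|^2+\mathcal H(J_v\setminus\Gamma')$ has a minimizer in $\mathcal A(b(t))$. To see this, apply (T7), Lemma 11 and (7) to a minimizing sequence $v_n$, with $\Gamma'$ in place of $\Gamma_0$ and $\Gamma_n=\Gamma'\cup J_{v_n}$.

Let $I_n=\{iT2^{-n}:0\le i\le2^n\}$ and $I_\infty=\bigcup_n I_n$. Fix $(u(0),\Gamma(0))$ as in assertion 1, and start every discrete evolution there. For consecutive times $s<t$ in $I_n$, let $u_n(t)$ be a minimizer with $\Gamma'=\Gamma_n(s)$, and put $\Gamma_n(t)=\Gamma_n(s)\cup J_{u_n(t)}$. Extend $u_n$, $\Gamma_n$ and $b_n=b|_{I_n}$ as constants on each $[s,t)$.

Each pair $(u_n(t),\Gamma_n(t))$ is stable for $b_n(t)$. In particular $\|e(u_n(t))\|\le\|e(b_n(t))\|\le C$. Compare $u_n(t)$ with $u_n(s)+b(t)-b(s)$ and sum over the time steps. The discrete energy then satisfies
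$$\mathcal E_n(t)\le\mathcal E(0)+\int_0^t\langle e(u_n),e(\dot b)\rangle\,ds+o(1),\qquad t\in I_n,\tag{11}$$
where the error tends to zero uniformly in $t$, by absolute continuity of $b$.

So the nondecreasing functions $\lambda_n(t)=\mathcal H(\Gamma_n(t))$ are uniformly bounded. By Helly's theorem, we may assume that they converge pointwise to a nondecreasing function $\lambda$.

*Step 3: the limit is stable.* Lemmas 11 and 12 and a diagonal extraction give, for each $t\in I_\infty$, a limit $u(t)$ with $e(u_n(t))\to e(u(t))$. For all $t\in[0,T]$ define
$$\Gamma(t)=\Gamma_0\cup\bigcup_{s\in I_\infty,\ s\le t}J_{u(s)} .$$
If $t\in I_\infty$, this set is inherited from $(\Gamma_n(t))$. Hence $(u(t),\Gamma(t))$ is stable and $\mathcal H(\Gamma(t))\le\lambda(t)$.

If $t\notin I_\infty$, choose $s_k\uparrow t$ in $I_\infty$. Apply Lemmas 11 and 12 to $(u(s_k),\Gamma(s_k))$. Along a subsequence this defines $u(t)$, with $e(u(s_k))\to e(u(t))$.

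For $s\in I_\infty$ with $s<t$, the set $J_{u(s)}$ is inherited from $(\Gamma(s_k))$, by Lemma 11 applied to a constant sequence. So $\Gamma(t)\cup J_{u(t)}$ is inherited. By (7), its measure is at most $\lim_k\mathcal H(\Gamma(s_k))=\mathcal H(\Gamma(t))$. Therefore $J_{u(t)}\subset\Gamma(t)$, the pair $(u(t),\Gamma(t))$ is stable, and $\mathcal E(s_k)\to\mathcal E(t)$.

*Step 4: energy balance.* Let $t\notin I_\infty$ be a continuity point of $\lambda$. By (10),
$$\limsup_n\|e(u_n(t))-e(u(s_k))\|^2\le2\big(\lambda(t)-\lambda(s_k)\big)+\|e(b(t)-b(s_k))\|^2 .$$
The right side tends to zero as $k\to\infty$. Thus $e(u_n(t))\to e(u(t))$ for all but countably many $t$. Dominated convergence in (11) gives
$$\mathcal E(t)\le\mathcal E(0)+\int_0^t\langle e(u),e(\dot b)\rangle\,ds$$
for $t\in I_\infty$. By Step 3, the same holds for every $t$.

For the reverse inequality, sum (9) over a subdivision $0=t_0<\dots<t_m=t$:
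$$\mathcal E(t)-\mathcal E(0)\ge\sum_i\int_{t_{i-1}}^{t_i}\langle e(u(t_i)),e(\dot b(s))\rangle\,ds-\frac12\sum_i\Big(\int_{t_{i-1}}^{t_i}\|e(\dot b)\|\,ds\Big)^2 .$$
By (10), the bounded map $s\mapsto e(u(s))$ is continuous wherever $s\mapsto\mathcal H(\Gamma(s))$ is, hence outside a countable set. As the mesh tends to zero, the right side therefore converges to $\int_0^t\langle e(u),e(\dot b)\rangle\,ds$. ∎
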